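\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\d{\displaystyle}
\def\e{{\varepsilon}}
\def\p{\partial}
\def\s{\sigma}
\def\wt{\widetilde}
\def\cE{{\cal E}}
\def\cF{{\cal F}}
\def\cN{{\cal N}}
\def\cQ{{\cal Q}}
\def\cR{{\cal R}}
\def\cT{{\cal T}}
\DeclareMathOperator{\Div}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{Def}{Definition}[section]

\title{Blow-up for the compressible Euler equations\\
in three space dimensions\\ with arbitrary profile and all amplitudes but one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
A compactly supported disturbance of a gas at rest in $\R^3$ is known to
blow up under various conditions on its size, sign or shape. We remove such
conditions for the isentropic Euler equations, with vorticity allowed.
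We prove that:
(I) for every nonzero smooth, compactly supported profile of the density and
the momentum, the solution blows up for all nonzero amplitudes with at most
one exception, and one exception does occur for some profiles;
(II) there is no exception under spherical symmetry, so that every
nontrivial spherical disturbance blows up.
\end{abstract}

\section{Introduction}
\par\quad
We are concerned with the Cauchy problem for an isentropic gas,
\begin{equation}
\label{IVP}
\left\{
\begin{array}{ll}
\rho_t+\Div(\rho v)=0 & \mbox{in}\ \R^3\times[0,\infty),\\
(\rho v)_t+\Div(\rho v\otimes v)+\nabla p(\rho)=0
& \mbox{in}\ \R^3\times[0,\infty),\\
\rho(x,0)=1+\e f(x),\ (\rho v)(x,0)=\e g(x), & x\in\R^3,
\end{array}
\right.
\end{equation}
where $p(\rho)=\rho^\gamma/\gamma$ with $\gamma>1$,
$f\in C_0^\infty(\R^3)$ and $g\in C_0^\infty(\R^3;\R^3)$.
The units are chosen so that the gas at rest has density and sound speed
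equal to $1$. The amplitude $\e\in\R$ is {\it not} assumed to be small.
We call it admissible if $\e\neq0$ and $1+\e f>0$ on $\R^3$.
\par
Let us begin with one space dimension, where the picture is complete.
By Lax \cite{Lax} and, for large data, Chen, Pan and Zhu \cite{CPZ},
a smooth solution blows up whenever its data contain a compression.
Hence every nontrivial compactly supported disturbance blows up.
The question is how much of this survives in three dimensions, where waves
decay and the gas may rotate. For model wave equations with a positive
nonlinearity, results for data of any size go back to John \cite{John}.
\par
For (\ref{IVP}), Sideris \cite{Sid} has proved the blow-up in two
situations. In the first, the radial momentum is large and the excess mass is
non-negative. In the second, the gas is compressed and outgoing, on average,
near the edge of the disturbance. His proofs rest on differential inequalities
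for spatial integrals, which need a positive initial value. The same holds for
later proofs with exponential test functions, such as that of Lai and
Schiavone \cite{LS}.
\par
Next we recall the constructive approach, which starts with Alinhac
\cite{A99} for quasilinear wave equations. Christodoulou \cite{Chr} and
Christodoulou and Miao \cite{CM} have described the formation of shocks from
small disturbances under a compression condition. For the most recent step in
this line, on the inevitability of shocks, see Klainerman, Wang, Yang and Yu
\cite{KWYY}. Luk and Speck \cite{LuS} and Buckmaster, Shkoller and Vicol
\cite{BSV} have obtained shocks with vorticity for data close to special
waves. Under spherical symmetry, Yin \cite{Yin} has treated small data, and
Chen, El-Katri and Hu \cite{CEH} supersonic expanding waves.
\par
On the other hand, nontrivial global solutions exist. Gavrilov \cite{Gav}
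has found a steady incompressible flow with compact support, and it yields a
steady solution of (\ref{IVP}); see Remark \ref{rem:sharp}. For other global
solutions near a constant state, see Yu \cite{Yu} and Abbrescia, Speck and Yu
\cite{ASY}. Thus the one-dimensional statement cannot hold literally.
As far as we know, the case of general data of arbitrary size has been open,
even under spherical symmetry. The blow-up results compare as follows.
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
profile & amplitude & reference\\
\hline
positive radial momentum & large & \cite{Sid}\\
\hline
positive near the edge & positive & \cite{Sid}\\
\hline
compressive, or spherical & small & \cite{Chr,CM,Yin}\\
\hline
arbitrary & all but at most one & Theorem \ref{thm:main}\\
\hline
spherical & all & Theorem \ref{thm:none}\\
\hline
\end{tabular}
\end{center}
\par
Our method is related to the work of Lai, Takamura and Wakasa \cite{LTW} on
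semilinear wave equations with the scale invariant damping $\mu u_t/(1+t)$.
They absorb this term, which need not be small, by the multiplier $(1+t)^\mu$.
At the price of a fixed power of $t$, the test function of Yordanov and Zhang
\cite{YZ}, which picks out the wave front, then works as in the undamped case.
Like them, we use this test function and accept the loss of a fixed power of $t$. Near the front of a solution of (\ref{IVP}), an
exponentially weighted energy $E$ satisfies
\[
\frac{dE}{dt}\le\left(\frac{\mu}{t}+\frac{\mu}{t\log(t_*/t)}\right)E
\quad\mbox{for}\ t<t_*.
\]
The coefficient is of scale invariant size both for large $t$ and near a
possible shock time $t_*$, and $\mu$ does not depend on the number of
derivatives in $E$. So the multiplier costs only a fixed power, which we
recover by interpolation. Combined with unique continuation from infinity,
this shows that a global solution must fall behind its sound cone.
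The test function of \cite{YZ} then gives a balance between a linear and a
quadratic quantity in $\e$, which two amplitudes cannot share.
\par
We also borrow the following ideas. Characteristic coordinates, in which a
shock is the vanishing of a Jacobian, are those of \cite{A99,Chr}, and energies
which may grow at the shock are from \cite{Chr}. The \lq\lq good unknown" is
due to Alinhac \cite{A89}. Our use of unique continuation is in the spirit of
Ionescu and Klainerman \cite{IK} and Alexakis, Schlue and Shao \cite{ASS}.
\par
The results are stated in Section 2. Section 3 contains the estimate of the
weighted energy. In Section 4 we deduce that the front of a global solution
recedes. The two blow-up theorems are proved in Sections 5 and 6.

\section{Main Result}
\par\quad
We work with the following class of solutions.
\begin{Def}
A smooth solution of (\ref{IVP}) on $[0,T)$ is a pair
$(\rho,v)\in C^\infty(\R^3\times[0,T))$ with $\rho>0$ which satisfies
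(\ref{IVP}). The lifespan $T(\e)$ is the supremum of all $T$ for which such
a solution exists.
\end{Def}

Smooth solutions exist locally in time and are unique; see Majda \cite{Majda}.
The function $W:=(\rho-1,\rho v)$ satisfies
\begin{equation}
\label{W}
W_t+B(\nabla)W=(0,-\Div K),
\qquad
B(\xi):=\begin{pmatrix}0&\xi^T\\ \xi&0\end{pmatrix},
\end{equation}
where
\[
K:=\rho v\otimes v+\wt p(\rho)I,
\qquad
\wt p(\rho):=p(\rho)-p(1)-(\rho-1)\ge0.
\]
On compact sets we have $|\Div K|\le C|W||\nabla W|\le C'|W|$. Hence, if $f$
and $g$ vanish for $|x|\ge R$, the energy inequality on backward cones gives
\begin{equation}
\label{support}
W(x,t)=0\quad\mbox{for}\ |x|\ge t+R.
\end{equation}
The conservation of mass and energy then gives
\begin{equation}
\label{energy}
\int_{\R^3}\left\{\frac12\rho|v|^2+\frac{\wt p(\rho)}{\gamma-1}\right\}dx
=\mbox{const.}
\end{equation}

\begin{thm}
\label{thm:main}
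Let $\gamma>1$ and $(f,g)\not\equiv(0,0)$.
Then $T(\e)<\infty$ for all admissible $\e$, with at most one exception.
\end{thm}

\begin{thm}
\label{thm:none}
Let $\gamma>1$ and $(f,g)\not\equiv(0,0)$. Assume one of the following.
\begin{itemize}
\item[(i)] The data are spherically symmetric, that is, $f(Ox)=f(x)$ and
$g(Ox)=Og(x)$ for all rotations $O$.
\item[(ii)] $g\equiv0$, and $f$ does not change its sign.
\end{itemize}
Then $T(\e)<\infty$ for all admissible $\e$.
\end{thm}

Both theorems are derived from the next property of global solutions.

\begin{thm}
\label{thm:front}
Suppose that a smooth solution on $[0,\infty)$ satisfies (\ref{support})
with some $R>0$. Then there are $\delta_1>0$ and $t_1>0$ such that
\begin{equation}
\label{recede}
W(x,t)=0\quad\mbox{for}\ |x|\ge t+R-\delta_1\ \mbox{and}\ t\ge t_1.
\end{equation}
\end{thm}

\begin{rem}
\label{rem:sharp}
Theorem \ref{thm:main} is sharp. By \cite{Gav}, there are smooth, compactly
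supported $u\not\equiv0$ and $\pi$ on $\R^3$ such that
\[
\Div u=0,\quad \Div(u\otimes u)+\nabla\pi=0,\quad u\cdot\nabla\pi=0.
\]
Replacing $(u,\pi)$ by $(\eta u,\eta^2\pi)$ with small $\eta>0$, we can define
$\rho>0$ by $p(\rho)=p(1)+\pi$. Then $(\rho,u/\sqrt\rho)$ is a steady solution.
Hence $T(1)=\infty$ for $f=\rho-1$ and $g=\sqrt\rho\,u$.
\end{rem}

\begin{rem}
In the case (ii), the blow-up for $\e f\ge0$ is covered by \cite{Sid}.
The new part is the rarefied case $\e f\le0$, for any depth and shape.
\end{rem}

\begin{rem}
Our proof is by contradiction. It gives no bound of $T(\e)$, and it does not
tell whether the first singularity is a shock. We also do not know whether
the exceptional solution in Theorem \ref{thm:main} can be irrotational.
\end{rem}

\section{Upper bound of the functional}
\par\quad
Put $\kappa:=(\gamma-1)/2$, and write the sound speed as
$c=\rho^\kappa=1+\kappa\theta$. Then $U:=(\theta,v)$ solves the symmetric system
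\begin{equation}
\label{sym}
U_t+\sum_{j=1}^3A^j(U)\p_jU=0,
\end{equation}
where
\[
A(U,\xi):=\sum_j\xi_jA^j(U)=B(\xi)+A_1(U,\xi),
\quad
A_1(U,\xi):=(v\cdot\xi)I+\kappa\theta B(\xi).
\]
The largest eigenvalue of $A(U,\xi)$ is $\Lambda(U,\xi)=v\cdot\xi+c|\xi|$.
\par
We introduce variables $(\s,s,\omega)$ with $\omega\in S^2$, and an unknown
$Y=(w,h)$, by
\begin{equation}
\label{coord}
t=e^\s,\quad x=\{t+s+h(\s,s,\omega)\}\omega,
\quad w(\s,s,\omega)=tU(x,t).
\end{equation}
Write $w=(w^0,w')\in\R\times\R^3$. Let $D=(D_1,D_2,D_3)$ be the gradient on
$S^2$, and set
\[
b:=\frac1t,\quad J:=1+h_s,\quad q:=\frac{1}{1+b(s+h)},\quad
\xi:=\omega-bqDh.
\]
As long as $J>0$, we have
\begin{equation}
\label{chain}
t\p_t=\p_\s-(t+h_\s)J^{-1}\p_s,
\qquad
t\nabla=qD+t\xi J^{-1}\p_s.
\end{equation}
Hence (\ref{sym}), multiplied by $t^2J$, becomes
\begin{equation}
\label{F}
\cF(Y):=JPw+t\cN w_s=0,
\end{equation}
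where
\[
P:=\p_\s-1+q\sum_jA^j(bw)D_j,
\qquad
\cN:=A(bw,\xi)-(1+bh_\s)I.
\]
We require that the surfaces $s=\mbox{const.}$ are characteristic, namely
\begin{equation}
\label{E}
\cE(Y):=h_\s-H=0,\qquad H:=t\{\Lambda(bw,\xi)-1\}.
\end{equation}
\par
Define the unit vectors $\nu:=(1,\xi/|\xi|)/\sqrt2$ and
$\nu_0:=(1,\omega)/\sqrt2$. Let $\Pi$ and $\Pi_0$ be the orthogonal
projections onto $\nu^\perp$ and $\nu_0^\perp$. Since
$\cN=c\{B(\xi)-|\xi|I\}-b\cE I$, every $Y$, whether it is a solution or not,
satisfies
\begin{equation}
\label{identity}
\nu\cdot\cF=J\cT-(\nu\cdot w_s)\cE,
\qquad\mbox{where}\ \cT(Y):=\nu\cdot Pw.
\end{equation}
In particular, $\cT=0$ for solutions of (\ref{F}) and (\ref{E}) with $J>0$.
\par
Next we separate the leading parts. Put
\[
\cN_0:=B(\omega)-I,\qquad \ell(w):=\kappa w^0+w'\cdot\omega.
\]
Then $\cN_0$ annihilates $\nu_0$ and is invertible on $\nu_0^\perp$, and
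$\ell(\nu_0)=(\kappa+1)/\sqrt2>0$. Because $D\cdot\omega=2$, we have
$\nu_0\cdot B(D)(\zeta\nu_0)=\zeta$ for scalar functions $\zeta$.
Together with $|\xi|^2=1+b^2q^2|Dh|^2$, this gives
\begin{equation}
\label{leading}
\begin{array}{rcl}
b\cF&=&\cN_0w_s+b\cQ_1,\\
\cE&=&h_\s-\ell(w)+b\cQ_2,\\
\cT&=&\p_\s(\nu_0\cdot w)+\nu_0\cdot B(D)\Pi_0w+b\cQ_3.
\end{array}
\end{equation}
Here each $\cQ_i$ is a polynomial without constant term in $Y$ and its first
derivatives $\p Y$. Its coefficients are smooth functions of
$(b,s,\omega,bY,b\p Y)$ for $b,bY,b\p Y$ near zero. Each monomial of $\cQ_1$
and $\cQ_3$ contains a component of $w$ or $\p w$.
\par
Let $Z$ stand for $\p_\s$, $\p_s$, or one of the three generators of the action
\[
(w^0,w',h)(\omega)\mapsto(w^0,O^{-1}w',h)(O\omega)
\]
of the rotations $O$. By rotational invariance, $Z$ commutes with $\Pi_0$ and
with the three linear leading parts in (\ref{leading}). For $0<\delta\le1$,
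we set
\[
\Sigma:=[R-\delta,R+1]\times S^2,\quad
|Y|_j:=\sum_{|\alpha|\le j}|Z^\alpha Y|,\quad
\|Y\|_j:=\sup_\Sigma|Y|_j,
\]
where $Z^\alpha$ runs over all products of $|\alpha|$ such operators.
Thus $\|Y\|_j$ is a function of $\s$, and it includes $\s$-derivatives.

\begin{lem}
\label{lem:boot}
There are an integer $l\ge17$ and a large number $\s_0$, depending only on
$\gamma$ and $R$, with the following property. Put $k:=2l-1$. Let
$0<\delta\le1$ and $\s_1\ge\s_0+1$. Let $Y$ be a smooth solution of (\ref{F})
and (\ref{E}) on $[\s_0,\s_1]\times\Sigma$ such that
\begin{equation}
\label{hyp}
\begin{array}{c}
J>0,\qquad Y=0\ \mbox{for}\ s\ge R,\qquad h=0\ \mbox{for}\ \s=\s_0,\\
\|Y\|_k\le1\ \mbox{for}\ \s_0\le\s\le\s_0+1.
\end{array}
\end{equation}
If
\[
M(\s_1):=\int_{\s_0}^{\s_1}e^{\s/4}
\left\{\|w_\s\|_l+\|h_\s-\ell(w)\|_l\right\}d\s\le1,
\]
then $M(\s_1)\le1/2$.
\end{lem}

Note that no quantitative lower bound of $J$ is assumed.
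\par\noindent
{\bf Proof.}
The letter $C_0$ denotes constants depending only on $\gamma$, while $C$ may
depend on $\gamma,R,l$. We write $X\lesssim X'$ for $X\le C\s^CX'$.
The number $\s_0$ is chosen after $l$. Hence we may use that any quantity
$\lesssim b$ is at most $e^{-\s/2}$.
\par
The assumptions give $\|w\|_l\le2$ and $\|h\|_l\le C\s$, so that $bY$ and
$b\p Y$ are small. A prime on $\cF,\cE,\cT,\cQ_i$ will mean the linearization
at $Y$. For $|\alpha|\le k$, we claim that
\begin{equation}
\label{product}
|tZ^\alpha(b\cQ_i)|\lesssim|Y|_{|\alpha|+1},
\qquad
|tZ^\alpha(b\cQ_i)-\cQ_i'[Z^\alpha Y]|\lesssim|Y|_k.
\end{equation}
Indeed, each term of $tZ^\alpha(b\cQ_i)$ is a bounded function times a
non-empty product of components of $Z^{\beta_j}Y$ with
$\sum_j(|\beta_j|-1)_+\le|\alpha|<2l$. So at most one factor has order greater
than $l$, and the others are $\lesssim1$. The terms of order $|\alpha|+1$
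agree with those of $\cQ_i'[Z^\alpha Y]$, up to commutators of lower order.
This proves (\ref{product}).
\par\medskip\noindent
{\it Step 1. Lower bound of $J$.}
By (\ref{leading}), we have
\begin{equation}
\label{first}
|\Pi_0w_s|+|J_\s-\ell(w_s)|\lesssim b.
\end{equation}
Fix $(s,\omega)$, and put $\beta:=\ell(w_s)|_{\s=\s_1}$. Since $M(\s_1)\le1$,
we have $|w_s(\s)-w_s(\s_1)|\le e^{-\s/4}$. Using $\ell(\nu_0)\neq0$, we get
\begin{equation}
\label{beta}
|J_\s-\beta|\le C_0e^{-\s/4},
\qquad
|w_s|\le C_0(|\beta|+e^{-\s/4}).
\end{equation}
Suppose that $J(\s)\le1/2$ at some $\s$. As $J(\s_0)=1$ and $\s_0$ is large,
(\ref{beta}) forces $\beta\le-1/(4\s)$. Then $J_\s\le\beta/2$ on $[\s,\s_1]$,
and $J(\s_1)>0$ implies that
\[
J(\s)\ge\frac{|\beta|}{2}(\s_1-\s),
\qquad\mbox{while}\quad |w_s(\s)|+\frac1\s\le C_0|\beta|.
\]
If $J(\s)>1/2$, we simply use $|w_s|\le2$. In both cases,
\begin{equation}
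\label{J}
a:=|w_s|+\frac1\s\le C_0\left(1+\frac{1}{\s_1-\s}\right)J
\quad\mbox{for}\ \s_0\le\s<\s_1.
\end{equation}
\par\medskip\noindent
{\it Step 2. The differentiated equations.}
For $|\alpha|\le k$, define the good unknowns by
\[
\Psi=\Psi_\alpha:=J^{-1}Z^\alpha h,
\qquad
V=V_\alpha:=Z^\alpha w-\Psi w_s.
\]
Then $Z^\alpha Y=(V,0)+\Psi(w_s,J)$. The second summand is an infinitesimal
change of the label $s$, and we have
\[
\cF'[\Psi(w_s,J)]=\p_s(\Psi\cF),
\quad
\cE'[\Psi(w_s,J)]=\Psi\p_s\cE+J(\Psi_\s-H_p\cdot D\Psi).
\]
Here the tangent vector $H_p$ is the derivative of $H$ with respect to $Dh$.
To check these formulas, note that $s$ enters $\cF$ and $\cE$ explicitly only
through $s+h$. In the first formula, the terms with $\Psi_\s$ and $D\Psi$
coming from $JPw$ cancel those coming from $t\cN w_s$.
Since $\cF=\cE=0$, it follows that
\begin{eqnarray}
JPV+t\cN V_s+{\cal Z}V&=&\cR_1:=\cF'[Z^\alpha Y],\label{eqV}\\
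J(\Psi_\s-H_p\cdot D\Psi)-H_w\cdot V&=&\cR_2:=\cE'[Z^\alpha Y],\label{eqPsi}
\end{eqnarray}
where ${\cal Z}V:=A_1(V,\xi)w_s+bJqA_1(V,D)w$.
In view of $H=\ell(w)-b\cQ_2$ and (\ref{first}), the coefficients satisfy
\begin{equation}
\label{coef}
|{\cal Z}|+|J_\s|\le C_0a,\qquad |H_w|\le C_0,\qquad
|\Div_{S^2}(JH_p)|\lesssim b.
\end{equation}
\par
Now apply $Z^\alpha$ to (\ref{leading}), whose left-hand sides vanish. Since
$Z^\alpha$ commutes with the leading parts, we find that
$\cR_1=\cQ_1'[Z^\alpha Y]-tZ^\alpha(b\cQ_1)$. The same formula, with an extra
factor $b$ and with $\cQ_2$ or $\cQ_3$, holds for $\cR_2$ or
$\cT'[Z^\alpha Y]$. Moreover, the linearization of (\ref{identity}) at our
solution reads
\[
\nu\cdot\cR_1=J\cT'[Z^\alpha Y]-(\nu\cdot w_s)\cR_2.
\]
Therefore (\ref{product}) yields
\begin{equation}
\label{remainder}
|\cR_1|\lesssim|Y|_k,
\qquad
|\nu\cdot\cR_1|+|\cR_2|\lesssim b|Y|_k.
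\end{equation}
\par\medskip\noindent
{\it Step 3. The functional.}
We set
\[
E(\s):=\int_\Sigma e^sJ{\cal G}\,dsd\omega,
\qquad
{\cal G}:=\sum_{|\alpha|\le k}\left(|V_\alpha|^2+\s^{-2}\Psi_\alpha^2\right).
\]
Note that $|Y|_k^2\lesssim{\cal G}$. Take the scalar product of (\ref{eqV})
with $2e^sV$, and integrate by parts on $\Sigma$, using
$\int_{S^2}D_j\zeta\,d\omega=2\int_{S^2}\omega_j\zeta\,d\omega$.
The derivatives of the coefficients add up to
\[
\begin{array}{l}
\d J_\s I+\sum_jD_j\{JqA^j(bw)\}+t\p_s\cN\\
\d\qquad=A_1(w_s,\xi)+J\sum_jD_j\{qA^j(bw)\}-q_sA(bw,Dh),
\end{array}
\]
because the terms with $J_\s$ and $DJ$ cancel. This matrix is bounded by
$C_0a$. We also have
\[
-\cN=c\{|\xi|I-B(\xi)\}\ge\frac12\Pi.
\]
So the boundary term at $s=R-\delta$ has a favorable sign, and the derivative
of the weight $e^s$ produces a positive term. We arrive at
\[
\frac{d}{d\s}\int_\Sigma e^sJ|V|^2+\frac t2\int_\Sigma e^s|\Pi V|^2
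\le\int_\Sigma e^s\left\{C_0(J+a)|V|^2+2V\cdot\cR_1\right\}.
\]
By (\ref{remainder}), the last term satisfies
\[
2V\cdot\cR_1\le\frac t2|\Pi V|^2+2b|\cR_1|^2+2|V||\nu\cdot\cR_1|
\le\frac t2|\Pi V|^2+C\s^Cb\,{\cal G}.
\]
Similarly, (\ref{eqPsi}), (\ref{coef}), (\ref{remainder}) and
$2\s^{-2}|\Psi||V|\le a(|V|^2+\s^{-2}\Psi^2)$ give
\[
\frac{d}{d\s}\int_\Sigma e^sJ\frac{\Psi^2}{\s^2}
\le\int_\Sigma e^s\left\{C_0a\left(|V|^2+\frac{\Psi^2}{\s^2}\right)
+C\s^Cb\,{\cal G}\right\}.
\]
We sum these inequalities over $\alpha$. All the constants depending on $l$
come with the factor $b$, and $C\s^Cb\le1/\s\le a$. Hence (\ref{J}) implies that
\begin{equation}
\label{ODI}
E'(\s)\le\mu\left(1+\frac{1}{\s_1-\s}\right)E(\s),
\end{equation}
where $\mu>0$ {\it depends only on $\gamma$}.
We now fix $l\ge\max\{17,2\mu+6\}$.
\par\medskip\noindent
{\it Step 4. The multiplier.}
By (\ref{ODI}), the function $t^{-\mu}(\s_1-\s)^\mu E(\s)$ is non-increasing.
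Since $E(\s_0)\le C$, we obtain
\[
E(\s)\le Ct^\mu\left(1+\frac{\s}{\s_1-\s}\right)^\mu\lesssim\Theta^\mu,
\qquad
\Theta(\s):=t\left(1+\frac{1}{\s_1-\s}\right).
\]
As (\ref{J}) gives $1/J\lesssim\Theta$, we have
$\int_\Sigma|Y|_k^2\lesssim\Theta^{\mu+1}$.
Let $\s\ge\s_0+1$. On the four-dimensional cylinder $[\s-1,\s]\times\Sigma$,
we use the embedding $H^k\subset C^{k-3}$ and the interpolation inequality
\[
\|Y\|_{C^{l+2}}\le C\|Y\|_{C^l}^{1-2/(l-4)}\|Y\|_{C^{k-3}}^{2/(l-4)}.
\]
The constants are uniform in $\delta$, as the $s$-interval has length between
$1$ and $2$. Since $\Theta$ is increasing, we get
\begin{equation}
\label{interp}
\|Y\|_{l+2}\lesssim\Theta^{(\mu+1)/(l-4)}\le\Theta^{1/2}.
\end{equation}
For $\s\le\s_0+1$, this follows from (\ref{hyp}).
\par\medskip\noindent
{\it Step 5. Conclusion.}
Integrating the first line of (\ref{leading}) in $s$ from $s=R$, we have
$\|\Pi_0w\|_{l+1}\lesssim b\|Y\|_{l+2}$. The other two lines and
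(\ref{interp}) then give
\begin{equation}
\label{low}
\|w_\s\|_l+\|h_\s-\ell(w)\|_l\lesssim b\|Y\|_{l+2}
\lesssim e^{-\s/2}\left\{1+(\s_1-\s)^{-1/2}\right\}.
\end{equation}
The singularity at $\s_1$ is integrable. Thus
$M(\s_1)\le Ce^{-\s_0/8}\le1/2$ for large $\s_0$.
\hfill$\Box$
\par\medskip
Each monomial of $\cQ_1$ and $\cQ_3$ contains $w$ or $\p w$, and
$\|Y\|_l\lesssim1$. So the argument of Step 5 also shows that
\begin{equation}
\label{gain}
\|\Pi_0w\|_{j+1}+\|w_\s\|_j\lesssim b\|w\|_{j+2}
\quad\mbox{for}\ 0\le j\le l-2.
\end{equation}

\section{Proof of Theorem \ref{thm:front}}
\par\quad
We shall employ the following case of H\"ormander's uniqueness theorem.
In this section, $\Box=\p_t^2-\Delta$ and $\p=(\p_t,\nabla)$.

\begin{lem}[H\"ormander {\cite[Theorem 28.3.4]{Hor}}]
\label{lem:UC}
Let $x_0\neq0$, and let $\varphi$ be of class $C^2$ in a neighborhood of
$(x_0,t_0)\in\R^3\times\R$. Assume that, in this neighborhood,
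\[
|\Box\varphi|\le C(|\p\varphi|+|\varphi|),
\qquad \varphi=0\ \mbox{for}\ |x|>|x_0|.
\]
Then $\varphi$ vanishes near $(x_0,t_0)$.
\end{lem}

The theorem applies because the cylinder $|x|=|x_0|$ is non-characteristic and
$|x|^2$ has a positive second derivative along every light ray. For a real
second order operator, this gives the strong pseudo-convexity.
\par\medskip\noindent
{\it Step 1. The coordinates exist for all time.}
Let $U$ correspond to the global solution in Theorem \ref{thm:front}.
Take $l$ and $\s_0$ from Lemma \ref{lem:boot}. If we substitute
$w=tU((t+s+h)\omega,t)$, then (\ref{E}) is a Hamilton--Jacobi equation on
$S^2$ for $s+h$, with a smooth Hamiltonian in the region $t+s+h>0$.
The parameter $s$ appears only in the initial condition $s+h=s$ at $\s=\s_0$.
By the method of characteristics, the solution is unique, is smooth in all
variables including $s$, and can be continued as long as it is bounded in
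$C^2$ and $t+s+h$ stays away from zero. Its $s$-derivative $J$ solves a
homogeneous linear transport equation with $J(\s_0)=1$. Hence $J>0$ as long as
$h$ exists.
\par
By (\ref{support}), we have $Y=0$ for $s\ge R$. Therefore, if $\delta>0$ is
small enough, $Y$ exists on $[\s_0,\s_0+1]\times\Sigma$ and satisfies
(\ref{hyp}) and $M(\s_0+1)\le1/2$. This choice of a thin layer replaces any
smallness of the data. Lemma \ref{lem:boot} and the continuity argument show
that $Y$ exists on $[\s_0,\infty)\times\Sigma$, with $M(\infty)\le1/2$.
\par\medskip\noindent
{\it Step 2. The solution decays rapidly in the layer.}
Since $M(\infty)<\infty$, $w$ converges in $C^l(\Sigma)$ as $\s\to\infty$.
By (\ref{gain}), the limit has the form $\zeta(s,\omega)\nu_0$.
By (\ref{first}),
\[
J/\s\longrightarrow\ell(\nu_0)\zeta_s\quad\mbox{uniformly on}\ \Sigma.
\]
Thus $J>0$ implies $\zeta_s\ge0$.
\par
On the other hand, the map $(s,\omega)\mapsto x$ is injective, with
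$dx=|x|^2J\,dsd\omega$. On its image we have $|U|\le2/t$, so that the
integrand of (\ref{energy}) is comparable to $|U|^2$. That integrand is
non-negative everywhere. Hence $\int_\Sigma|w|^2J\,dsd\omega$ is bounded in $\s$.
Dividing by $\s$ and passing to the limit, we get
\[
\int_\Sigma\zeta^2\zeta_s\,dsd\omega=0.
\]
So $\zeta^3$ is independent of $s$. As it vanishes for $s\ge R$, we conclude
that $\zeta\equiv0$.
\par
We may now integrate (\ref{gain}) from $\s=\infty$. By induction,
$\|w\|_{l-2i}\lesssim b^i$ for $2i\le l$, and in particular
$\|w\|_1\lesssim b^8$. Letting $\s_1\to\infty$ in (\ref{beta}), we also get
$|J_\s|\le C_0e^{-\s/4}$, and hence $J\ge1/2$. Thus $s+h\le R-\delta/2$ at
$s=R-\delta$. By (\ref{chain}), we obtain
\begin{equation}
\label{decay}
|U|+|\p U|\le Ct^{-8}
\quad\mbox{for}\ |x|\ge t+R-\frac\delta2,\ t\ge e^{\s_0}.
\end{equation}
\par\medskip\noindent
{\it Step 3. The potential.}
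Consider the region in (\ref{decay}) for large $t$, where $|v|\le1/2$.
A particle path, followed backward from a point of this region, stays in it and
enters $\{|x|>t+R\}$ within time $2$. Along the path, $\mbox{curl}\,v/\rho$
solves a homogeneous linear ordinary differential equation.
So $\mbox{curl}\,v=0$ in the region for large $t$. There, the function
\[
\varphi(r\omega,t):=-\int_r^\infty v(r'\omega,t)\cdot\omega\,dr'
\]
satisfies $\nabla\varphi=v$ and Bernoulli's law
\begin{equation}
\label{Bernoulli}
\varphi_t+\frac{|v|^2}{2}+\frac{c^2-1}{\gamma-1}=0.
\end{equation}
Differentiating this in $t$ and using (\ref{sym}), we have
\[
\Box\varphi=-v\cdot v_t+cv\cdot\nabla\theta+(c^2-1)\Div v.
\]
Therefore (\ref{decay}) and (\ref{Bernoulli}) imply that
\begin{equation}
\label{phi}
|\Box\varphi|\le Ct^{-8}|\p\varphi|,
\qquad
|\varphi|+|\p\varphi|+|\p^2\varphi|\le Ct^{-8}.
\end{equation}
\par\medskip\noindent
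{\it Step 4. Unique continuation from infinity.}
Put $\tau:=t+R+1$ and $r:=|x|$, so that $\varphi=0$ for $\tau-r\le1$.
We apply the conformal inversion
\[
\wt t\pm\wt r=-\frac{1}{\tau\pm r},
\qquad
\wt x=\wt r\omega,
\qquad
\wt r\,\wt\varphi(\wt x,\wt t)=r\varphi(x,t),
\]
for which
\[
\wt r\,\wt\Box\wt\varphi=(\tau^2-r^2)^2\,r\Box\varphi.
\]
The set where $|\tau-r-1|$ is small and $t$ is large corresponds to the part
$\wt t+\wt r<0$ of a neighborhood of the sphere
\[
\Gamma:=\{\wt r=1/2,\ \wt t=-1/2\}.
\]
In this set, $\tau^2-r^2\le Ct$ and
$r|\p\varphi|\le C(|\wt\p\wt\varphi|+|\wt\varphi|)$. So (\ref{phi}) gives
\begin{equation}
\label{inverted}
|\wt\Box\wt\varphi|\le C(|\wt\p\wt\varphi|+|\wt\varphi|).
\end{equation}
Each derivative $\wt\p$ costs at most a factor $t^2$. Hence the derivatives of
$\wt\varphi$ up to order two are $O(t^{-3})$, and they tend to zero as
$\wt t+\wt r\to0$. Extended by zero to $\wt t+\wt r\ge0$, the function
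$\wt\varphi$ is thus of class $C^2$ and satisfies (\ref{inverted}) in a full
neighborhood of $\Gamma$. Wherever $\wt\varphi\neq0$, we have $\tau-r>1$, and so
\[
\wt r=\frac12\left(\frac{1}{\tau-r}-\frac{1}{\tau+r}\right)<\frac12.
\]
By Lemma \ref{lem:UC}, $\wt\varphi$ vanishes in a neighborhood of the compact
set $\Gamma$. This means that $\varphi=0$ for $\tau-r\le1+\delta_1$ and
$t\ge t_1$, with some $\delta_1,t_1>0$. There we have $v=0$, and $\rho=1$ by
(\ref{Bernoulli}). Theorem \ref{thm:front} is proved.
\hfill$\Box$

\section{Proof of Theorem \ref{thm:main}}
\par\quad
For $\lambda\ge1$, we use the rescaled test function of Yordanov and Zhang
\cite{YZ},
\[
\psi(x,t):=e^{-\lambda t}\phi(x),
\qquad
\phi(x):=\int_{S^2}e^{\lambda x\cdot\omega}d\omega.
\]
It satisfies $\Delta\phi=\lambda^2\phi$, $|\nabla\phi|\le\lambda\phi$ and
$|\nabla^2\phi|\le\lambda^2\phi$. On any fixed ball, we also have
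\begin{equation}
\label{test}
C^{-1}\lambda^{-1}e^{\lambda|x|}\le\phi(x)\le4\pi e^{\lambda|x|},
\qquad
\nabla^2\phi\ge C^{-1}\phi I.
\end{equation}
For the lower bounds, restrict the integrals to a cap of radius
$\lambda^{-1/2}$ around the direction of $x$. On this cap,
$e^{\lambda x\cdot\omega}\ge C^{-1}e^{\lambda|x|}$, and the integral of
$\omega\otimes\omega$ over it is at least $C^{-1}\lambda^{-2}I$.
From now on, constants may depend on the solutions but not on $\lambda$.
\par
The next lemma says that $\phi$ sees a smooth function only where that
function is very small.

\begin{lem}
\label{lem:flat}
Let $G$ be a smooth vector-valued function supported in $\{|x|\le L\}$.
Let $N$ be a positive integer, and put
$X:=\{x:|G|+|\nabla G|\ge\lambda^{-N}\}$. Then
\[
\int_X\phi\,dx\le\lambda^{-N}\int_{\R^3}\phi|G|^2dx
\quad\mbox{for}\ \lambda\ge\lambda_0,
\]
where $\lambda_0$ depends only on $N$, $L$ and a bound of $\|G\|_{C^{2N+2}}$.
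\end{lem}
{\bf Proof.}
We may assume that $X\neq\emptyset$. Let $x_0=|x_0|\omega_0$, $\omega_0\in S^2$,
be a point of $X$ with the largest modulus. Then
$\int_X\phi\,dx\le Ce^{\lambda|x_0|}$. Put $\eta:=\lambda^{-1/2}$, and let
${\bf B}$ be the ball of radius $\eta$ centered at $x_0+2\eta\omega_0$.
Consider the Taylor polynomial of $G$ at $x_0$ of degree $2N+1$. By scaling and
the equivalence of norms on polynomials of this degree, we have
\[
\eta^{2N+1}\le|G(x_0)|+\eta|\nabla G(x_0)|
\le C\left(\eta^{-3/2}\|G\|_{L^2({\bf B})}+\eta^{2N+2}\right).
\]
Hence $\|G\|_{L^2({\bf B})}^2\ge\lambda^{-2N-3}$ for large $\lambda$.
Since $|x|\ge|x_0|+\eta$ on ${\bf B}$, (\ref{test}) gives
\[
\int_{\R^3}\phi|G|^2dx\ge C^{-1}\lambda^{-2N-4}e^{\sqrt\lambda}e^{\lambda|x_0|}.
\]
The factor $e^{\sqrt\lambda}$ exceeds any power of $\lambda$, which proves the
lemma.
\hfill$\Box$
\par\medskip
Let $R$ be the maximum of $|x|$ on the support of $(f,g)$. Suppose that $\e$ is
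admissible and $T(\e)=\infty$. Take $\delta_1$ and $t_1$ from Theorem
\ref{thm:front}, and set
\[
G=(G^0,G'):=\frac{W}{\e},
\qquad
I(\lambda):=\int_0^{t_1}dt\int_{\R^3}\psi|G|^2dx.
\]
We write $O(\lambda^{-\infty})$ for quantities which are $O(\lambda^{-N})$ for
every $N$ as $\lambda\to\infty$. Applying Lemma \ref{lem:flat} at each
$t\in[0,t_1]$, and splitting the integral into $X$ and its complement, we get
\begin{equation}
\label{cubic}
\int_0^{t_1}dt\int_{\R^3}\psi|G|^2(|G|+|\nabla G|)dx
=O(\lambda^{-\infty})I(\lambda).
\end{equation}
\par
Now define the functional
\[
F(t):=\int_{\R^3}\left\{\lambda(\rho-1)\psi+\rho v\cdot\nabla\psi\right\}dx.
\]
It follows from (\ref{W}), $\psi_t=-\lambda\psi$ and
$\Delta\psi=\lambda^2\psi$ that
\begin{equation}
\label{F'}
F'(t)=\int_{\R^3}K:\nabla^2\psi\,dx.
\end{equation}
The initial value is linear in $\e$, namely
\[
F(0)=\e y(\lambda),
\qquad
y(\lambda):=\int_{\R^3}(\lambda f\phi+g\cdot\nabla\phi)dx.
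\]
By (\ref{recede}), we have $|F(t_1)|\le C\lambda e^{\lambda(R-\delta_1)}$.
By the choice of $R$, the function $G$ does not vanish identically in
$\{|x|-t>R-\delta_1/2,\ 0<t<t_1\}$. Hence
$I(\lambda)\ge C^{-1}\lambda^{-1}e^{\lambda(R-\delta_1/2)}$, and so
$F(t_1)=O(\lambda^{-\infty})I(\lambda)$. Moreover,
\[
K=\e^2\left\{G'\otimes G'+\kappa(G^0)^2I\right\}+O(|G|^3).
\]
Integrating (\ref{F'}) over $[0,t_1]$ and using (\ref{cubic}), we obtain the
balance
\begin{equation}
\label{balance}
y(\lambda)+\e Q(\lambda)=O(\lambda^{-\infty})I(\lambda),
\end{equation}
where
\[
Q(\lambda):=\int_0^{t_1}dt\int_{\R^3}
\left\{G'\cdot(\nabla^2\psi)G'+\kappa(G^0)^2\Delta\psi\right\}dx.
\]
By (\ref{test}) and $\kappa>0$, this quantity satisfies
\begin{equation}
\label{coercive}
C^{-1}I(\lambda)\le Q(\lambda)\le C\lambda^2I(\lambda).
\end{equation}
\par
Assume now that two admissible amplitudes $\e_1\neq\e_2$ give global solutions.
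We may take the same $\delta_1$ and $t_1$ for both. Denote the corresponding
quantities by $G_i,I_i,Q_i$. The difference $\wt G:=G_1-G_2$ vanishes at $t=0$,
and (\ref{W}) gives
\[
|\wt G_t+B(\nabla)\wt G|\le C\sum_{i=1}^2|G_i||\nabla G_i|
\quad\mbox{for}\ 0\le t\le t_1.
\]
Since $\psi_t+|\nabla\psi|\le0$, we have the weighted energy inequality
\begin{equation}
\label{weighted}
\frac{d}{dt}\int_{\R^3}\psi|\wt G|^2dx
\le\int_{\R^3}\psi|\wt G|^2dx
+C\sum_{i=1}^2\int_{\R^3}\psi|G_i|^2|\nabla G_i|^2dx.
\end{equation}
Gronwall's inequality and (\ref{cubic}) yield
\[
\int_0^{t_1}dt\int_{\R^3}\psi|\wt G|^2dx=O(\lambda^{-\infty})(I_1+I_2).
\]
By Schwarz's inequality, $Q_1-Q_2=O(\lambda^{-\infty})(I_1+I_2)$.
The term $y(\lambda)$ is the same for both solutions. Subtracting the two
relations (\ref{balance}), we therefore get
\[
(\e_1-\e_2)Q_i=O(\lambda^{-\infty})(I_1+I_2)\quad\mbox{for}\ i=1,2.
\]
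In view of (\ref{coercive}), this gives
$I_1+I_2=O(\lambda^{-\infty})(I_1+I_2)$. That is impossible for large
$\lambda$, because $I_1+I_2>0$. Theorem \ref{thm:main} is proved.
\hfill$\Box$

\section{Proof of Theorem \ref{thm:none}}
\par\quad
Suppose that $T(\e)=\infty$ for an admissible $\e$, and let $R$ be as in
Section 5.
\par
We start with the case (i). By uniqueness, $\rho$ is radial and
$\rho v=m(r,t)x/r$, where $r=|x|$. By (\ref{W}), on compact subsets of
$\{r>0,\ t\ge0\}$ we have
\begin{equation}
\label{radial}
|(\p_r\pm\p_t)(\rho-1\pm m)|\le C|W|.
\end{equation}
Let ${\cal A}$ be the set of all $R'\in\R$ for which there is $t'>0$ such that
$W=0$ for $r\ge t+R'$ and $t\ge t'$. It contains $R$. We claim that every
$R'\in{\cal A}$ satisfies
\begin{equation}
\label{sideways}
W=0\quad\mbox{for}\ r>\max\{t+R',R-t,0\},\ t\ge0.
\end{equation}
Take a point $(r_0,t_0)$ in this set and a number $r_1>\max\{r_0,t'+R\}$.
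Consider the triangle
\[
r_0\le r\le r_1,\qquad|t-t_0|\le r-r_0.
\]
Its points with $t=0$ have $r>R$. So we can extend $W$ by zero to the part
$t<0$ of the triangle, and (\ref{radial}) remains valid. On the side $r=r_1$,
we have $W=0$, by (\ref{support}) for $t\le t'$, and by $R'\in{\cal A}$ for
$t\ge t'$. Integrating (\ref{radial}) along the characteristics from this side,
and applying Gronwall's inequality in $r$, we see that $W=0$ in the triangle.
This proves (\ref{sideways}).
\par
Assume that $R_*:=\inf{\cal A}$ is finite. Then (\ref{sideways}) holds with
$R'=R_*$, so that $R_*\in{\cal A}$. We apply Theorem \ref{thm:front} with a
large initial time $t'$ and the radius $t'+R_*$. It gives
$R_*-\delta_1\in{\cal A}$, which is a contradiction. Hence
$\inf{\cal A}=-\infty$, and (\ref{sideways}) shows that $W\equiv0$ at $t=R$.
By (\ref{energy}), the initial data are trivial, contrary to the assumption.
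\par
We turn to the case (ii). The weighted energy inequality for $G$, derived as
(\ref{weighted}), gives $I(\lambda)\le C\int\phi f^2dx$. Since $f$ has one sign
and $g\equiv0$, it follows from (\ref{balance}) and (\ref{coercive}) that
\[
\lambda\int_{\R^3}\phi|f|dx=|y(\lambda)|\le C\lambda^2\int_{\R^3}\phi f^2dx.
\]
On the other hand, Lemma \ref{lem:flat} for $f$ with $N=2$ yields
\[
\int_{\R^3}\phi f^2dx
\le\lambda^{-2}\int_{\R^3}\phi|f|dx+C\int_X\phi\,dx
\le C\lambda^{-2}\int_{\R^3}\phi|f|dx.
\]
As $f\not\equiv0$, these two inequalities are incompatible for large $\lambda$.
Theorem \ref{thm:none} is proved.
\hfill$\Box$

\end{document}
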